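\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\pf{\noindent{\bf Proof. }}
\def\qed{\hfill$\Box$\medskip}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\OO{\mathcal O}\def\XX{\mathcal X}\def\RR{\mathcal R}
\def\bs{\backslash}
\title{Integer matrices in sheets and Jordan classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For every sheet of $\mathfrak{gl}_n$ we determine the order of magnitude of the number of its integer points of norm at most $H$, including the power of $\log H$. This gives the order of magnitude of the number of integer matrices whose centralizer has a given dimension, or whose minimal polynomial has a given degree. We also find the growth exponent of every Jordan class. The main step is the bound $H^{\dim\OO/2}(\log H)^{O(1)}$ for the number of integer points in an arbitrary conjugacy class $\OO$, with constants depending only on $n$.
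\end{abstract}

\section{Introduction}

A matrix $X\in M_n(\C)$ is determined up to conjugacy by its invariant factors $f_1,\ldots,f_k$, where $f_1$ is the minimal polynomial and $f_{j+1}$ divides $f_j$. Their degrees form a partition $\lambda=(d_1,\ldots,d_k)$ of $n$. The matrices with a given $\lambda$ form a sheet $S_\lambda$, that is, an irreducible component of a locus on which the dimension of the centralizer is constant \cite{kraft,BK}. Each sheet is a finite union of Jordan classes, obtained by fixing the shape of the Jordan form and letting the eigenvalues vary. We study the following problem: how many integer matrices of norm at most $H$ lie in a given sheet, or in a given Jordan class?

The answer was known for a few sheets. If $\lambda$ is a hook, the closure of $S_\lambda$ consists of the sums of a scalar and a matrix of bounded rank, and the count follows from Katznelson's theorem on matrices of fixed rank \cite{katz}. Afifurrahman and Wicaksono \cite{AW} have recently considered the distribution of the dimension of the centralizer of an integer matrix. Their results include the lower bound $H^{n+1}\log H$ for $\lambda=(2,1^{n-2})$ and the matching upper bound for $n=3$. Upper bounds for the number of non-diagonalizable matrices are given in \cite{OS}.

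Our main result, Theorem \ref{thm:sheet}, gives the answer for all sheets. Put $m_j=d_j-d_{j+1}$, with $d_{k+1}=0$, and
\begin{equation}\label{eq:abr}
a(\lambda)=\binom n2-\sum_j(j-1)d_j,\quad b(\lambda)=\sum_j\binom{m_j+1}2,\quad r(\lambda)=\#\{j~|~m_j>0\}.
\end{equation}
The conjugacy classes in $S_\lambda$ have dimension $2a(\lambda)$. We show that the number of integer matrices in $S_\lambda$ of norm at most $H$ has the exact order
$$H^{a(\lambda)+b(\lambda)}(\log H)^{r(\lambda)-1}.$$
Theorem \ref{thm:jordan} gives the power of $H$ for every Jordan class. We do not obtain asymptotic formulas, nor the power of $\log H$ for a general Jordan class.

Both theorems rest on an estimate for a single conjugacy class which is uniform along the sheet. By Theorem \ref{thm:uniform}, any class $\OO$ contains $O_n(H^{\dim\OO/2}(\log H)^{C})$ integer matrices of norm at most $H$, where $C$ depends only on $n$. For a fixed irreducible characteristic polynomial, Eskin, Mozes and Shah \cite{EMS} proved an asymptotic formula of order $H^{n(n-1)/2}$. Habegger, Ostafe and Shparlinski conjectured that the upper bound $H^{n(n-1)/2+o(1)}$ holds uniformly in the polynomial \cite[Conjecture 1.1]{HOS}; see \cite{BGS,hab} for recent progress. Theorem \ref{thm:uniform} contains that bound. For counting in sheets we need the smaller exponent which it provides for the non-regular classes.

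The method is to average over lattices close to $\Z^n$ and to attach to a matrix the flags generated by short cyclic vectors. The average then unfolds into an integral over matrices in Hessenberg form, which is computed in Section \ref{sec:hess}. Inserting a sum over vectors in order to unfold an orbital integral is an idea of Rankin--Selberg type, see \cite{JZ,yun}, and coordinates on the sheets of $\mathfrak{gl}_n$ built from cyclic vectors go back to Bongartz \cite{bon}. The lower bounds use the mean value theorem of Siegel and Weil for the centralizer. No estimates for class numbers or $L$-functions are needed.

\subsection{Notation}

Throughout, $H\geq3$. Implied constants, and the positive constants $c$ and $C$, depend only on $n$ and may change from line to line. We write $|v|$ and $\|X\|$ for the Euclidean norms of a vector and of a matrix. The eigenvalues of $X$ have modulus at most $\|X\|$.

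Let $G=G_n$ be the group of real $n\times n$ matrices of determinant $\pm1$ and let $\Gamma=\Gamma_n=GL_n(\Z)$. We give $\Gamma\bs G$ its invariant probability measure. For $h\in G$ we put $|v|_h=|h^{-1}v|$ and $\|X\|_h=\|h^{-1}Xh\|$. If a set $\XX$ of matrices is stable under conjugation by $\Gamma$, we put
$$N_h(\XX,H)=\#\{X\in\XX\cap M_n(\Z)~|~\|X\|_h\leq H\},\qquad M(\XX,H)=\int_{\Gamma\bs G}N_h(\XX,H)\,dh,$$
and $N=N_1$. Let $\Omega$ be the set of $h\in G$ such that $h$ and $h^{-1}$ have operator norm at most $2$. Then $\|X\|_h\leq4\|X\|$ for $h\in\Omega$, and $\int_\Omega\Phi\ll\int_{\Gamma\bs G}\Phi$ for every $\Gamma$-invariant $\Phi\geq0$. In particular,
\begin{equation}\label{eq:NM}N(\XX,H)\ll M(\XX,4H).\end{equation}

The invariant factors of an integer matrix are monic and lie in $\Z[x]$. There are $O(H^{m(m+1)/2})$ monic polynomials of degree $m$ in $\Z[x]$ whose roots have modulus at most $H$. Applying this to the factors, we see that $O(H^{m(m+1)/2-1})$ of them are reducible.

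\section{Averaging over lattices}\label{sec:average}

In this section we collect three standard integration formulas and derive a partial converse to \eqref{eq:NM}. References are \cite{borel,weil46,weil}. All integrands are measurable and non-negative.

Let $(n_1,\ldots,n_q)$ be a composition of $n$. We consider the flags $F=(F_1\subset\cdots\subset F_q=\Q^n)$ with $\dim F_i/F_{i-1}=n_i$. Let $F^0$ be the standard one, and let $U$ be the unipotent radical of its stabilizer. We define $y_i=y_i(F,h)>0$ by requiring that the lattice $(F_i\cap\Z^n)/(F_{i-1}\cap\Z^n)$ have covolume $y_i^{n_i}$ for the norm induced by $|\cdot|_h$. Thus $\prod y_i^{n_i}=1$. Assume that $\Phi(\gamma F,\gamma h\kappa)=\Phi(F,h)$ for $\gamma\in\Gamma$ and $\kappa\in O(n)$. As $\Gamma$ is transitive on flags, the Iwasawa decomposition gives
\begin{equation}\label{eq:unfold}
\int_{\Gamma\bs G}\sum_F\Phi(F,h)\,dh=c\iiint\Phi(F^0,u\ell y^{-1})\prod_{i<j}\Bigl(\frac{y_i}{y_j}\Bigr)^{n_in_j}du\,d^\times y\,d\ell.
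\end{equation}
Here $u\in U(\Z)\bs U(\R)$ and $\ell\in\prod\Gamma_{n_i}\bs G_{n_i}$, both with probability measures, and $y$ is the block scalar matrix with entries $y_i$.

Next, let $Y\subset M_n$ be a $U$-orbit for conjugation which is defined over $\Q$. Suppose that some of the matrix entries give an isomorphism of $Y$ with an affine space. Lebesgue measure in these coordinates is $U$-invariant, because $U$ has no non-trivial characters. Let $\delta_p$ be the measure of $Y(\Q_p)\cap M_n(\Z_p)$ in these coordinates. Then
\begin{equation}\label{eq:unip}
\int_{U(\Z)\bs U(\R)}\ \sum_{X\in Y\cap M_n(\Z)}\varphi(u^{-1}Xu)\,du=\prod_p\delta_p\cdot\int_{Y(\R)}\varphi.
\end{equation}
This is obtained by unfolding over $U(\Q)\bs U(\mathbb A)$: unipotent groups have trivial Galois cohomology, Tamagawa number $1$ and strong approximation.

Finally, suppose that $\Q^n$ is a vector space of dimension $\nu\geq2$ over a number field $E$, and let $L=SL_\nu(E\otimes\R)\subset G$. The mean value theorem of Siegel and Weil, together with strong approximation for $SL_\nu$, gives
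\begin{equation}\label{eq:siegel}
\int_{(\Gamma\cap L)\bs L}\ \sum_{0\neq v\in\Z^n}\varphi(z^{-1}v)\,dz=\int_{\R^n}\varphi,
\end{equation}
where $dz$ is the invariant probability measure.

For a monic irreducible $g\in\Z[x]$ of degree $m$ we set
$$\OO(g,\nu)=\{X\in M_{m\nu}(\Z)~|~g(X)=0\}.$$
Let $\Theta_\rho(h)$ be the number of non-zero $v\in\Z^n$ with $|v|_h\leq\rho$, and let $\beta_\rho$ be the volume of a ball of radius $\rho$ in $\R^n$.

\begin{lemma}\label{lem:escape}Let $\nu\geq2$ and $\XX=\OO(g,\nu)$. Then
\begin{enumerate}
\item $\int_{\Gamma\bs G}N_h(\XX,H)\Theta_\rho(h)\,dh=\beta_\rho M(\XX,H)$.
\item $M(\XX,H)\ll N(\XX,CH)$.
\end{enumerate}
\end{lemma}
\pf An element $X\in\XX$ makes $\Q^n$ a vector space of dimension $\nu$ over $E=\Q[x]/(g)$. Let $L$ be as above and let $\Gamma_X$ be the centralizer of $X$ in $\Gamma$. The determinants over $E$ of the elements of $\Gamma_X$ are algebraic units. Hence $\Gamma_XL$ is a closed normal subgroup of $GL_\nu(E\otimes\R)$, and so it is unimodular. It centralizes $X$. Thus, for any function $\Phi\geq0$ on $\Gamma\bs G$,
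$$\int_{\Gamma\bs G}N_h(\XX,H)\Phi(h)\,dh=\sum_X\int_{\Gamma_XL\bs G}1_{\|X\|_h\leq H}\int_{(\Gamma\cap L)\bs L}\Phi(zh)\,dz\,dh,$$
where $X$ runs through representatives of the $\Gamma$-orbits in $\XX$, and the measures do not depend on $\Phi$. By \eqref{eq:siegel} the inner integral equals $\beta_\rho$ for $\Phi=\Theta_\rho$. Comparison with $\Phi=1$ gives 1.

Choose $\rho$ with $\beta_\rho=1/2$, and let $\Phi$ be the characteristic function of the set $K$ on which $\Theta_\rho=0$. Every inner integral is then at least $1/2$, so $M(\XX,H)\leq2\int_KN_h(\XX,H)\,dh$. By Mahler's criterion $K$ is relatively compact in $\Gamma\bs G$. Hence $N_h(\XX,H)\leq N(\XX,CH)$ on $K$, and 2 follows.\qed

\section{Matrices in Hessenberg form}\label{sec:hess}

In this section we fix monic polynomials $f_1,\ldots,f_k\in\Z[x]$ of positive degrees $d_1,\ldots,d_k$, such that $f_{j+1}$ divides $f_j$. We put $c_j=d_1+\cdots+d_j$ and $c_0=0$, and we let $n=c_k+n'$ with $n'\geq0$. The indices $c_{j-1}+1,\ldots,c_j$ form the $j$-th {\em block}. Let
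$$I=\{1,\ldots,c_k\}\setminus\{c_1,\ldots,c_k\},\qquad A=\sum_{i\in I}(n-i).$$

Let $t=(t_i)_{i\in I}$ be a family of non-zero real numbers, and let $X'$ be a real $n'\times n'$ matrix with $f_k(X')=0$. We denote by $Y(t,X')$ the variety of $n\times n$ matrices $X$ such that:
\begin{itemize}
\item[(a)] the lower right $n'\times n'$ corner of $X$ is $X'$;
\item[(b)] $X_{i+1,i}=t_i$ for $i\in I$, and all other entries below the diagonal in the first $c_k$ columns vanish;
\item[(c)] for every $j$, the rows of $f_j(X)$ of index greater than $c_{j-1}$ vanish.
\end{itemize}
The $j$-th diagonal block of $X$ is cyclic and is annihilated by $f_j$, so its characteristic polynomial is $f_j$. The $A$ entries $X_{i+1,l}$ with $i\in I$ and $l>i$ will be called {\em free}. Let $U$ be the unipotent group attached to the composition $(1,\ldots,1,n')$, where the last part is omitted if $n'=0$. Conditions (a), (b), (c) are stable under conjugation by $U$.

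\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item The free entries give an isomorphism of $Y(t,X')$ with affine $A$-space. The other entries are polynomials over $\Z$ in the free entries, the entries of $X'$, the $t_i^{\pm1}$ and the coefficients of the $f_j$. These polynomials are homogeneous of degree $1$, if matrix entries and the $t_i$ have degree $1$ and the coefficient of $x^{d_j-s}$ in $f_j$ has degree $s$.
\item $Y(t,X')$ is a single $U$-orbit.
\end{enumerate}
\end{lemma}
\pf Let $\varepsilon_1,\ldots,\varepsilon_n$ be the standard row vectors and let $X$ satisfy (a) and (b). For $0\leq s<d_j$ put
$$w_{c_j-s}=(t_{c_j-1}\cdots t_{c_j-s})^{-1}\varepsilon_{c_j}X^s,$$
and put $w_i=\varepsilon_i$ for $i>c_k$. By (b), $w_i-\varepsilon_i$ is a combination of the $\varepsilon_l$ with $l>i$, and it only involves rows of $X$ of index greater than $i$. So the matrix $w$ with rows $w_i$ lies in $U$. Since $f_l$ divides $f_j$ for $l\geq j$ and $f_k(X')=0$, condition (c) is equivalent to
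$$\varepsilon_{c_j}f_j(X)=0,\qquad j=1,\ldots,k.$$
Let $\sigma=c_{j-1}+1$. The left hand side is the sum of $t_\sigma\cdots t_{c_j-1}\varepsilon_\sigma X$ and of a vector which only involves rows of $X$ of index greater than $\sigma$, and whose first $\sigma-1$ entries vanish. The equations for $j=k,\ldots,1$ can therefore be solved successively and uniquely for the first rows of the blocks. They are homogeneous, whence 1.

For $X\in Y(t,X')$, the matrix of right multiplication by $X$ in the basis $(w_i)$ depends only on $t$, $X'$ and the $f_j$. This matrix is $wXw^{-1}$, whence 2.\qed

For integral $t$ and $X'$, let $\delta_p(t,X')$ be the measure of the set of free entries in $\Z_p^A$ for which $X\in M_n(\Z_p)$, and let $\delta(t,X')=\prod_p\delta_p(t,X')$. By Lemma \ref{lem:structure}, $\delta_p(t,X')=1$ if $p$ divides no $t_i$.

\begin{lemma}\label{lem:density}There is a constant $C_1$, depending only on $n$, with the following properties.
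\begin{enumerate}
\item For $T\geq3$, the sum of $\delta(t,X')$ over all integral $t$ with $0<|t_i|\leq T$ is $O((\log T)^{C_1})$.
\item Assume that $f_1=\cdots=f_k=g$ is irreducible and that $X'$ has characteristic polynomial $g$. Then
$$\sum_t\delta(t,X')\ll\omega(g):=\prod_{p\,|\,{\rm disc}\,g}\Bigl(1+\frac{C_1}p\Bigr).$$
\end{enumerate}
\end{lemma}
\pf Suppose that $v=\max_iv_p(t_i)$ is positive, and that it is attained at an index $i$ in the $j$-th block. Write the principal submatrix of $X$ on the indices greater than $i$ as
$$\begin{pmatrix}Z&B\\0&X''\end{pmatrix},$$
where $Z$ occupies the indices $i+1,\ldots,c_j$. The entries of $B$, and those of $Z$ on or above the diagonal, are free. The matrix $X''$ is determined by the free entries in its own rows.

If $X\in M_n(\Z_p)$, then $X$ is block triangular modulo $p^v$, with a cut after the index $i$. By (c), the above submatrix is annihilated by $f_j$ modulo $p^v$. In particular $f_j(Z)_{11}\equiv0$ modulo $p^v$. When the other free entries are fixed, $f_j(Z)_{11}$ is a monic polynomial of degree $d_j$ in $Z_{11}$. So $Z_{11}$ lies within distance $p^{-v/n}$ of one of its roots, and
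\begin{equation}\label{eq:dp}\delta_p(t,X')\leq n\,p^{-\lceil v/n\rceil}.\end{equation}
There are at most $(v+1)^n$ families $(v_p(t_i))_{i\in I}$ with maximum $v$. The sum of the bounds \eqref{eq:dp} over all non-zero families is therefore $O(1/p)$. Hence the sum in 1 is $\ll\prod_{p\leq T}(1+C_1/p)\ll(\log T)^{C_1}$.

In case 2, suppose that $p$ does not divide ${\rm disc}\,g$. Fix an integral $X''$ and reduce modulo $p$. The condition $g(Z)=0$ holds with probability at most $n/p$. If it holds, then $Z$ and $X''$ have a common eigenvalue, because every root of $g$ is an eigenvalue of $X'$. So the linear map $D\mapsto ZD-DX''$ is not surjective. Our submatrix is annihilated by the separable polynomial $g$, so it is semisimple, and $B$ must lie in the image of this map. Thus $\delta_p(t,X')\leq n/p^2$. Together with \eqref{eq:dp}, this shows that the factor at $p$ is $1+O(p^{-2})$, and 2 follows.\qed

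We need the analogous estimate at the real place. Let $V(t,X',H)$ be the volume of $\{X\in Y(t,X')(\R)~|~\|X\|\leq H\}$ with respect to the free entries.

\begin{lemma}\label{lem:volume}
\begin{enumerate}
\item $V(t,X',H)=0$ unless $\|X'\|\leq H$ and $|t_i|\leq H$ for every $i$. In that case $V(t,X',H)\ll H^A\prod_{i\in I}(|t_i|/H)^{1/n^2}$.
\item If $\|X'\|\leq H$, the roots of $f_1$ have modulus at most $H$, and $H\leq|t_i|\leq2H$ for every $i$, then $V(t,X',CH)\geq H^A$.
\end{enumerate}
\end{lemma}
\pf 1. The first assertion is clear. Let $X\in Y(t,X')(\R)$ with $\|X\|\leq H$, let $i\in I$ lie in the $j$-th block, and define $Z$ as before. The roots of $f_j$ are eigenvalues of $X$. So replacing $t_i$ by $0$ changes the entries of $f_j(X)$ by $O(|t_i|H^{d_j-1})$, and (c) gives $f_j(Z)_{11}\ll|t_i|H^{d_j-1}$. When the other free entries are fixed, this confines $Z_{11}$ to a set of measure $O(H(|t_i|/H)^{1/d_j})$. Hence $V\ll H^A(|t_i|/H)^{1/n}$ for every $i\in I$, and we take the geometric mean of these bounds.

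2. By the homogeneity in Lemma \ref{lem:structure}, all entries of $X$ are $O(H)$ as soon as the free entries lie in $[0,H]$.\qed

Let $\XX'\subset M_{n'}(\Z)$ be a $\Gamma_{n'}$-stable set of matrices annihilated by $f_k$. If $n'=0$, it consists of the empty matrix. We say that a flag $F=\gamma F^0$ of type $(1,\ldots,1,n')$, with $\gamma\in\Gamma$, is {\em adapted} to $X\in M_n(\Z)$ if $\gamma^{-1}X\gamma\in Y(t,X')$ for some $t$ and some $X'\in\XX'$. This does not depend on the choice of $\gamma$.

For such flags we write $y_1,\ldots,y_n$ for the diagonal entries of the matrix $y$ in Section \ref{sec:average}, so that the last $n'$ of them are equal. We put
$$s_j=y_{c_{j-1}+1},\qquad R_j=\prod_{l>c_{j-1}}y_l.$$
Thus $R_j$ is the covolume of $\Z^n/(F_{c_{j-1}}\cap\Z^n)$, and $s_j$ is the length of a primitive vector of this lattice on the line $F_{c_{j-1}+1}/F_{c_{j-1}}$.

\begin{proposition}\label{prop:formula}For every measurable function $\psi\geq0$ of $s=(s_1,\ldots,s_k)$ we have
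\begin{multline*}
\int_{\Gamma\bs G}\ \sum_{\|X\|_h\leq H}\ \sum_{F\ {\rm adapted\ to}\ X}\psi(s)R_1\cdots R_k\,dh\\
=c\int_{\Gamma_{n'}\bs G_{n'}}\sum_{X'\in\XX'}\sum_t\delta(t,X')\int\psi(s)\prod_js_j^{n-c_{j-1}}\;V(\tau,\ell^{-1}X'\ell,H)\,d^\times y\,d\ell,
\end{multline*}
where $t$ runs through $(\Z\setminus\{0\})^I$ and $\tau_i=t_iy_{i+1}/y_i$.
\end{proposition}
\pf We apply \eqref{eq:unfold}, and then \eqref{eq:unip} to each $Y(t,X')$. The map $X\mapsto y\ell^{-1}X\ell y^{-1}$ carries $Y(t,X')$ to $Y(\tau,\ell^{-1}X'\ell)$. It multiplies volumes by $\prod_{i\in I}\prod_{l>i}y_{i+1}/y_l$. Dividing the density in \eqref{eq:unfold} by this factor, we obtain
$$\prod_{i\in I}\Bigl(\frac{y_i}{y_{i+1}}\Bigr)^{n-i}\ \prod_j\prod_{l>c_j}\frac{y_{c_j}}{y_l}.$$
The factors belonging to the $j$-th block telescope to $s_j^{n-c_{j-1}}/R_j$.\qed

For fixed $t$, the measure $d^\times y$ is a constant multiple of the product of the multiplicative Haar measures in the $|\tau_i|$ and in $s_1,\ldots,s_k$, provided that $n'>0$. If $n'=0$ the same holds with $s_k$ omitted. In that case $s_k$ is determined by $\prod y_l=1$, which reads
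\begin{equation}\label{eq:det}\prod_js_j^{d_j}=\prod_j\ \prod_{c_{j-1}<i<c_j}|t_i/\tau_i|^{c_j-i}.\end{equation}

\section{A bound which is uniform along sheets}

In order to apply Proposition \ref{prop:formula} to an upper bound, we show that every matrix has many adapted flags. We use the function
$$\psi_0(s)=\prod_js_j^{-1}1_{s_j\leq C_0},$$
where $C_0$ is a sufficiently large constant depending only on $n$.

\begin{lemma}\label{lem:flags}Let $f_1,\ldots,f_k$ be the first $k$ invariant factors of $X\in M_n(\Z)$, and let $\XX'$ consist of the integer matrices whose invariant factors are the remaining ones. Then, for $h\in\Omega$,
$$\sum_{F\ {\rm adapted\ to}\ X}\psi_0(s)R_1\cdots R_k\gg1.$$
\end{lemma}
\pf We build $F$ one block at a time. Suppose that $F_{c_{j-1}}$ is $X$-stable and that $X$ has invariant factors $f_j,f_{j+1},\ldots$ on $\Q^n/F_{c_{j-1}}$. Let $\Lambda$ be the image of $\Z^n$ in this quotient. It has covolume $R_j$ and is generated by vectors of length at most $2$. Its Voronoi cells therefore have bounded diameter, so a ball of suitable bounded radius contains $\gg R_j^{-1}$ points of $\Lambda$.

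Call $v\in\Lambda$ {\em maximal} if its annihilator in $\Q[x]$ is $(f_j)$. The other vectors lie in the union of at most $n$ proper subspaces, namely the kernels of $(f_j/\pi)(X)$ for the irreducible factors $\pi$ of $f_j$. Some combination $v_0$ of the generators, with coefficients in $\{0,\ldots,n\}$, avoids these subspaces. Then for every $v\in\Lambda$ one of $v,v+v_0,\ldots,v+nv_0$ is maximal. So, if $C_0$ is large enough, there are $\gg R_j^{-1}$ maximal vectors of length at most $C_0$.

A maximal vector $v$ extends the flag by the spans of $v,Xv,\ldots,X^{s-1}v$ for $1\leq s\leq d_j$. The cyclic submodule generated by $v$ is a direct summand. Hence the new quotient has invariant factors $f_{j+1},\ldots$, and the construction can be continued. A given extension comes from at most $2C_0/s_j$ of our vectors, and it has $s_j\leq C_0$. So the sum of $R_j/s_j$ over the extensions obtained in this way is $\gg1$.

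The flags obtained after $k$ steps are adapted to $X$. Summing over the choices for $j=k,\ldots,1$ in turn gives the statement.\qed

\begin{theorem}\label{thm:uniform}For every conjugacy class $\OO\subset M_n(\C)$ we have
$$N(\OO,H)\ll H^{\dim\OO/2}(\log H)^C,$$
where $C$ and the implied constant depend only on $n$.
\end{theorem}
\pf We may assume that $\OO$ contains an integer matrix. Let $f_1,\ldots,f_k$ be all of its invariant factors, so that $n'=0$. The centralizer has dimension $\sum_j(2j-1)d_j$, so
$$A=\binom n2-\sum_j(n-c_j)=\binom n2-\sum_j(j-1)d_j=\frac12\dim\OO.$$
By Lemma \ref{lem:flags} and Proposition \ref{prop:formula},
$$N(\OO,H)\ll\sum_t\delta(t)\int\prod_js_j^{n-c_{j-1}-1}1_{s_j\leq C_0}\;V(\tau,4H)\,d^\times y,$$
where the empty matrix has been dropped from the notation. The exponent of $s_j$ is positive for $j<k$ and non-negative for $j=k$. We bound the factor involving $s_k$ by a constant, and integrate over $s_1,\ldots,s_{k-1}$ and the $|\tau_i|$. By Lemma \ref{lem:volume}, each integral is $O(H^A)$.

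If the integrand does not vanish, then $s_j\leq C_0$ and $|\tau_i|\leq4H$ for all $i$ and $j$. As the $t_i$ are non-zero integers, \eqref{eq:det} then gives $|t_i|\ll H^{n^2}$. Lemma \ref{lem:density} (1) concludes the proof.\qed

\section{Rectangular sheets}

In this section $n=m\nu$ and $\lambda=(m^\nu)$. We put $a_\nu=a(\lambda)=\nu^2m(m-1)/2$. Let $\RR(m,\nu)\subset S_\lambda$ be the union of the sets $\OO(g,\nu)$ over all monic irreducible $g\in\Z[x]$ of degree $m$. We first compare $\OO(g,\nu)$ with $\OO(g,1)$, uniformly in $g$.

\begin{proposition}\label{prop:compare}We have
\begin{enumerate}
\item $N(\OO(g,\nu),H)\ll H^{a_\nu-a_1}\,\omega(g)\,M(\OO(g,1),4H)$.
\item $N(\OO(g,\nu),CH)\gg H^{a_\nu-a_1}N(\OO(g,1),H)$.
\end{enumerate}
\end{proposition}
\pf By \eqref{eq:NM} we may assume that $\nu\geq2$.

1. We argue as in Theorem \ref{thm:uniform}, with $k=\nu-1$, $f_j=g$ and $\XX'=\OO(g,1)$. Now $A=a_\nu-a_1$. Since $n'>0$, all the exponents $n-c_{j-1}-1$ are positive. So the integral over $y$ in Proposition \ref{prop:formula}, with $\psi=\psi_0$ and with $4H$ in place of $H$, is $O(H^A)$. It vanishes unless $\|X'\|_\ell\leq4H$. We sum over $t$ by Lemma \ref{lem:density} (2).

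2. We apply Proposition \ref{prop:formula} with $k=1$, $f_1=g$, $\XX'=\OO(g,\nu-1)$ and $\psi=1_{s_1\leq1}$, and with $CH$ in place of $H$. Now $A=a_\nu-a_{\nu-1}$ and $R_1=1$.

A matrix with an adapted flag lies in $\OO(g,\nu)$ by (c). The flag is determined by the matrix and by its first line, which is spanned by an integer vector of length $s_1$. By Lemma \ref{lem:escape} (1), the left hand side is therefore at most $\beta_1M(\OO(g,\nu),CH)$.

On the right hand side we keep only the term $t=(1,\ldots,1)$, for which $\delta=1$, and the range $\|X'\|_\ell\leq H$, $H\leq\tau_i\leq2H$. Lemma \ref{lem:volume} (2) applies in this range and gives
$$M(\OO(g,\nu),CH)\gg H^{a_\nu-a_{\nu-1}}M(\OO(g,\nu-1),H).$$
We iterate this inequality. Lemma \ref{lem:escape} (2) replaces $M$ by $N$ on the left, and \eqref{eq:NM} does so on the right.\qed

\begin{lemma}\label{lem:regular}We have $\sum_g\omega(g)M(\OO(g,1),H)\ll H^{m^2}$, where $g$ runs through the monic irreducible polynomials of degree $m$ in $\Z[x]$.
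\end{lemma}
\pf We may assume that $m\geq2$. Only polynomials with $0<|{\rm disc}\,g|\ll H^{m^2}$ contribute. Such a discriminant has $O(\log H)$ prime factors, so the primes $p>\frac18\log H$ contribute a bounded factor to $\omega(g)$. In particular $\omega(g)\ll(\log H)^C$. The product $Q$ of all primes $p\leq\frac18\log H$ is at most $H^{1/4}$.

We integrate over a Siegel set in $G_m$. Thus $h=uy^{-1}\kappa$, with $u$ in a fixed compact set of unitriangular matrices, $\kappa\in O(m)$ and $y_i\ll y_{i+1}$. The Haar density is $\prod_{i<j}y_i/y_j$. The condition $\|X\|_h\leq H$ confines $X$ to a box $|X_{ij}|\leq CHy_j/y_i$. If $X$ has irreducible characteristic polynomial, it is not block triangular, and this forces $y_{i+1}/y_i\ll H$ for all $i$. The number of integer points in the box, multiplied by the density, is then
$$\ll H^{m^2}\prod_{i<j}\Bigl(\frac{y_i}{y_j}+\frac1H\Bigr)\ll H^{m^2}\prod_i\frac{y_i}{y_{i+1}}.$$
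So the range $y_m/y_1>H^{1/2}$ contributes $O(H^{m^2-1/(2m)}(\log H)^C)$.

In the remaining range all sides of the box are $\gg H^{1/2}$. Its integer points are covered by $O((H/Q)^{m^2})$ complete systems of residues modulo $Q$. The discriminant of the characteristic polynomial is a non-zero polynomial modulo every prime $p$, so it vanishes on a proportion $O(1/p)$ of the matrices modulo $p$. Hence the sum of the weights $\omega$ over the matrices to be counted is $\ll H^{m^2}\prod_{p|Q}(1+O(p^{-2}))\ll H^{m^2}$. The Siegel set has finite volume, whence the statement.\qed

\begin{corollary}\label{cor:rect}Let $\lambda=(m^\nu)$. For large $H$,
$$M(\RR(m,\nu),H)\ll H^{a(\lambda)+b(\lambda)}\ll N(\RR(m,\nu),H).$$
\end{corollary}
\pf We have $a(\lambda)+b(\lambda)=a_\nu-a_1+m^2$. For $\nu=1$ the upper bound follows from Lemma \ref{lem:regular}. For $\nu\geq2$ we combine that lemma with Lemma \ref{lem:escape} (2) and Proposition \ref{prop:compare} (1).

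By Theorem \ref{thm:uniform}, only $O(H^{m^2-1}(\log H)^C)$ integer $m\times m$ matrices of norm at most $H$ have reducible characteristic polynomial. So $N(\RR(m,1),H)\gg H^{m^2}$, and we sum Proposition \ref{prop:compare} (2) over $g$.\qed

\section{Arbitrary sheets and Jordan classes}

We now pass from rectangular sheets to arbitrary ones by parabolic induction. The numbers $a(\lambda)$, $b(\lambda)$ and $r(\lambda)$ were defined in \eqref{eq:abr}.

\begin{theorem}\label{thm:sheet}For every partition $\lambda$ of $n$ and all sufficiently large $H$,
$$N(S_\lambda,H)\asymp H^{a(\lambda)+b(\lambda)}(\log H)^{r(\lambda)-1}.$$
\end{theorem}
\pf We write $a,b,r$ for $a(\lambda),b(\lambda),r(\lambda)$. The class of an integer matrix $X\in S_\lambda$ is determined by the monic polynomials $g_j=f_j/f_{j+1}\in\Z[x]$, where $f_{k+1}=1$. They have degrees $m_j$. Let $\nu_1<\cdots<\nu_r$ be the indices $j$ with $m_j>0$. Let $S^\circ_\lambda$ be the set of integer matrices in $S_\lambda$ for which the $g_{\nu_i}$ are irreducible and pairwise distinct. The other integer matrices in $S_\lambda$ of norm at most $H$ lie in $O(H^{b-1})$ classes. By Theorem \ref{thm:uniform} their number is $O(H^{a+b-1}(\log H)^C)$. It is thus enough to count in $S_\lambda^\circ$.

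For $X\in S^\circ_\lambda$, the space $\Q^n$ is the direct sum of the subspaces $\ker g_{\nu_i}(X)$. They have dimensions $n_i=\nu_im_{\nu_i}$, and $X$ has the rectangular type $\lambda_i=(m_{\nu_i}^{\nu_i})$ on the $i$-th one. Comparing the dimensions of centralizers, we find
\begin{equation}\label{eq:add}a=\sum_{i<j}n_in_j+\sum_ia(\lambda_i),\qquad b=\sum_ib(\lambda_i).\end{equation}

{\em Upper bound.} We attach to $X\in S_\lambda^\circ$ the flag $F_i=\ker(g_{\nu_1}\cdots g_{\nu_i})(X)$. If $\|X\|\leq H$, then $F_i$ is the kernel of an integer matrix with entries $O(H^n)$. So the covolume of $F_i\cap\Z^n$ lies between $1$ and $H^C$, and $H^{-C}\leq y_i(F,h)\leq H^C$ for $h\in\Omega$.

Let $\Phi(F,h)$ be the number of $X\in S^\circ_\lambda$ with flag $F$ and $\|X\|_h\leq4H$ if the $y_i$ lie in this range, and let $\Phi(F,h)=0$ otherwise. Then $N(S^\circ_\lambda,H)$ is bounded by a constant times \eqref{eq:unfold}.

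The matrices with flag $F^0$ are block upper triangular. Their diagonal blocks $X_i\in\RR(m_{\nu_i},\nu_i)$ have pairwise coprime characteristic polynomials. Hence the block upper triangular matrices with given $X_i$ form a single $U$-orbit, to which \eqref{eq:unip} applies with $\delta_p=1$ for all $p$. For given $X_i$, the integral over $u$ vanishes unless $\|X_i\|_{\ell_i}\leq4H$ for all $i$, and it is $\ll\prod_{i<j}(Hy_j/y_i)^{n_in_j}$. The powers of the $y_i$ cancel against the density in \eqref{eq:unfold}, and the range of $y$ has measure $O((\log H)^{r-1})$. Therefore
$$N(S^\circ_\lambda,H)\ll H^{\sum_{i<j}n_in_j}(\log H)^{r-1}\prod_iM(\RR(m_{\nu_i},\nu_i),4H).$$
Corollary \ref{cor:rect} and \eqref{eq:add} give the upper bound.

{\em Lower bound.} We use induction on $r$. The case $r=1$ is Corollary \ref{cor:rect}. For $r\geq2$ put $w=n_1$ and $w'=n-w$, and let $\lambda'$ be the partition of $w'$ obtained by replacing $m_{\nu_1}$ with $0$.

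We consider the primitive sublattices $W\subset\Z^n$ of rank $w$, and write $D(W)$ for the covolume of $W$. By \cite{schmidt}, the number of those with $D(W)\leq T$ is asymptotic to a positive multiple of $T^n$. Call $W$ {\em good} if neither $W$ nor $\Z^n/W$, rescaled to covolume $1$, has a non-zero vector shorter than a constant $\eta>0$.

Replacing $|\cdot|$ with $|\cdot|_h$, for $h\in\Omega$, changes lengths and covolumes by bounded factors. So we may estimate the number of the other $W$ with $D(W)\leq T$ by \eqref{eq:unfold}, in which the density is now the $n$-th power of the covolume. This number is $\ll\epsilon(\eta)T^n$, where $\epsilon(\eta)$ is the total measure of the unimodular lattices of rank $w$ or $w'$ having a non-zero vector shorter than $C\eta$. Since $\epsilon(\eta)\to0$ as $\eta\to0$, we can fix $\eta$ so that there are $\gg T^n$ good $W$ with $D(W)\leq T$ for all large $T$. By partial summation,
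\begin{equation}\label{eq:log}\sum_{W\ {\rm good},\ D(W)\leq H^{1/4}}D(W)^{-n}\gg\log H.\end{equation}

Fix a lattice $W$ occurring in this sum. Up to bounded distortion, $W$ and $\Z^n/W$ are isometric to $D(W)^{1/w}\Z^w$ and $D(W)^{-1/w'}\Z^{w'}$. By induction, $\Z^n/W$ has $\gg H^{a(\lambda')+b(\lambda')}(\log H)^{r-2}$ endomorphisms $X_2\in S^\circ_{\lambda'}$ of norm at most $H/2$. By Corollary \ref{cor:rect}, $W$ has $\gg H^{a(\lambda_1)+b(\lambda_1)}$ endomorphisms $X_1\in\RR(m_{\nu_1},\nu_1)$ of norm at most $H/2$. For given $X_2$, those $X_1$ which share an eigenvalue with $X_2$ lie in at most $r-1$ classes. By Theorem \ref{thm:uniform} we may discard them.

Consider the matrices $X\in M_n(\Z)$ which preserve $W$ and induce $X_1$ and $X_2$. With respect to the orthogonal decomposition of $\R^n$ defined by $W$, their off-diagonal blocks run through a translate of the lattice ${\rm Hom}(\Z^n/W,W)$. This lattice has covolume $D(W)^n$ and covering radius $O(D(W)^2)=O(H^{1/2})$. So $\gg H^{ww'}D(W)^{-n}$ of these matrices have norm at most $H$. Each of them lies in $S_\lambda^\circ$ and determines $W=\Z^n\cap\ker g_{\nu_1}(X)$. We sum over $X_1$, $X_2$ and $W$, and conclude by \eqref{eq:add} and \eqref{eq:log}.\qed

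The conditions in the next statement define finite disjoint unions of sheets, so it follows at once from Theorem \ref{thm:sheet}.

\begin{corollary}\label{cor:central}Let $P$ be the set of partitions of $n$ with $\sum_j(2j-1)d_j=z$ (respectively, with $d_1=d$), and assume that $P\neq\emptyset$. Let $(e,r)$ be the lexicographic maximum of $(a(\lambda)+b(\lambda),r(\lambda))$ on $P$. Then the number of integer $n\times n$ matrices of norm at most $H$ whose centralizer has dimension $z$ (respectively, whose minimal polynomial has degree $d$) is $\asymp H^e(\log H)^{r-1}$ for large $H$.
\end{corollary}

We turn to Jordan classes. Let $(m_\mu)$ be a family of non-negative integers, indexed by the non-empty partitions, with $\sum_\mu|\mu|m_\mu=n$. The corresponding Jordan class $J$ consists of the matrices which have, for every $\mu$, exactly $m_\mu$ eigenvalues whose Jordan blocks have sizes $\mu$. We let $2a(J)$ be the dimension of the conjugacy classes in $J$, and we put $b(J)=\sum_\mu\binom{m_\mu+1}2$.

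\begin{theorem}\label{thm:jordan}For every Jordan class $J\subset M_n(\C)$ and all sufficiently large $H$,
$$H^{a(J)+b(J)}\ll N(J,H)\ll H^{a(J)+b(J)}(\log H)^C.$$
\end{theorem}
\pf We only consider partitions $\mu$ with $m_\mu>0$. For an integer matrix in $J$, the eigenvalues of type $\mu$ are the roots of a monic polynomial $g_\mu\in\Z[x]$ of degree $m_\mu$. These polynomials determine the conjugacy class. The matrices of norm at most $H$ therefore lie in $O(H^{b(J)})$ classes, and Theorem \ref{thm:uniform} gives the upper bound.

For the lower bound, choose pairwise distinct irreducible polynomials $g_\mu$. We form block upper triangular matrices $X$ with one diagonal block from $\OO(g_\mu,\nu)$ for each $\mu$ and each column of $\mu$, where $\nu$ is the length of the column. Let $q$ be the number of entries above the diagonal blocks. The centralizer of an element of $J$ has dimension $\sum m_\mu\nu^2$, the sum being over the blocks. So $a(J)=q+\sum\nu^2m_\mu(m_\mu-1)/2$.

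Fix the diagonal blocks; they are diagonalizable. If $\alpha$ is a root of $g_\mu$, the generalized $\alpha$-eigenspace of $X$ has a flag which is lowered by $X-\alpha$, and whose successive quotients have the column lengths of $\mu$ as dimensions. Among the operators lowering such a flag, a general one has Jordan type $\mu$ and maximizes the ranks of all powers \cite{kraft}. Every such operator arises from some complex values of the $q$ entries. Hence $X\in J$ outside the zero set of a non-zero polynomial in these entries, namely a product of suitable minors of the matrices $(X-\alpha)^s$. Its degree is bounded in terms of $n$. So $\gg H^q$ choices of integer entries in $[0,H]$ give an element of $J$.

For $g$ irreducible of degree $m$ put $\xi(g)=N(\OO(g,1),H)H^{-m(m-1)/2}$. The partition $\mu$ has $\mu_1$ columns, so Proposition \ref{prop:compare} (2) yields
$$N(J,CH)\gg H^{a(J)}\sum_{(g_\mu)}\prod_\mu\xi(g_\mu)^{\mu_1},$$
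where the $g_\mu$ are irreducible and pairwise distinct. In degree $m$, the function $\xi$ is supported on $O(H^{m(m+1)/2})$ polynomials, and its sum is $\gg H^{m(m+1)/2}$ by Corollary \ref{cor:rect}. By H\"older's inequality, the sum over all families $(g_\mu)$ of irreducible polynomials is $\gg H^{b(J)}$. By Theorem \ref{thm:uniform} we have $\xi\ll(\log H)^C$, so the families with a repetition contribute $O(H^{b(J)-1}(\log H)^C)$. This proves the lower bound.\qed

\begin{remark}We conclude with two examples.
\begin{enumerate}
\item Let $\lambda=(k+1,1^{n-k-1})$ with $1\leq k\leq n-2$. Theorem \ref{thm:sheet} gives the order $H^{nk+1}\log H$. This agrees with the order $H^{nk}\log H$ found in \cite{katz} for matrices of rank $k$.
\item A sheet of larger dimension may contain fewer integer points. The $7\times7$ matrices with minimal polynomial of degree $5$ form the two sheets $S_{(5,2)}$ and $S_{(5,1,1)}$, of dimensions $43$ and $41$. Their counting functions have orders $H^{28}\log H$ and $H^{29}\log H$, respectively. So almost all such integer matrices lie in the smaller sheet.
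\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AW}{\sc M. Afifurrahman, W. B. Wicaksono,}
{\em Statistics of centralizers of integer matrices,}
arXiv:2611.11287.

\bibitem{bon}{\sc K. Bongartz,}
{\em Schichten von Matrizen sind rationale Variet\"aten,}
Math. Ann. 283, 53--64 (1989).

\bibitem{borel}{\sc A. Borel,}
{\em Introduction aux groupes arithm\'etiques,}
Hermann, Paris (1969).

\bibitem{BK}{\sc W. Borho, H. Kraft,}
{\em \"Uber Bahnen und deren Deformationen bei linearen Aktionen reduktiver Gruppen,}
Comment. Math. Helv. 54, 61--104 (1979).

\bibitem{BGS}{\sc T. Browning, F. Gundlach, W. Sawin,}
{\em Counting matrices with given characteristic polynomial,}
arXiv:2610.18226.

\bibitem{EMS}{\sc A. Eskin, S. Mozes, N. Shah,}
{\em Unipotent flows and counting lattice points on homogeneous varieties,}
Ann. of Math. 143, 253--299 (1996).

\bibitem{hab}{\sc P. Habegger,}
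{\em Counting integral matrices with given cubic characteristic polynomial,}
arXiv:2610.34973.

\bibitem{HOS}{\sc P. Habegger, A. Ostafe, I. E. Shparlinski,}
{\em Integer matrices with a given characteristic polynomial and multiplicative dependence of matrices,}
arXiv:2203.03880.

\bibitem{JZ}{\sc H. Jacquet, D. Zagier,}
{\em Eisenstein series and the Selberg trace formula. II,}
Trans. Amer. Math. Soc. 300, 1--48 (1987).

\bibitem{katz}{\sc Y. R. Katznelson,}
{\em Integral matrices of fixed rank,}
Proc. Amer. Math. Soc. 120, 667--675 (1994).

\bibitem{kraft}{\sc H. Kraft,}
{\em Parametrisierung von Konjugationsklassen in $\mathfrak{sl}_n$,}
Math. Ann. 234, 209--220 (1978).

\bibitem{OS}{\sc A. Ostafe, I. E. Shparlinski,}
{\em On the sparsity of non-diagonalisable integer matrices and matrices with a given discriminant,}
arXiv:2312.12626.

\bibitem{schmidt}{\sc W. M. Schmidt,}
{\em Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height,}
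Duke Math. J. 35, 327--339 (1968).

\bibitem{weil46}{\sc A. Weil,}
{\em Sur quelques r\'esultats de Siegel,}
Summa Brasil. Math. 1, 21--39 (1946).

\bibitem{weil}{\sc A. Weil,}
{\em Adeles and Algebraic Groups,}
Progress in Mathematics 23, Birkh\"auser (1982).

\bibitem{yun}{\sc Z. Yun,}
{\em Orbital integrals and Dedekind zeta functions,}
arXiv:1303.2420.

\end{thebibliography}
\end{document}
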